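# Six-functor formalisms without enhancements, and Nori motivic sheaves from pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that constructible motivic spectra form the initial *triangulated* six-functor formalism. No model-categorical or ∞-categorical enhancement is assumed, either for the target or for the morphisms. The proof rests on a presentation of finite motivic homotopy types by affine schemes. The same presentation shows that, over every quasi-projective variety, Ivorra's category of perverse Nori motives is equivalent to that of Ivorra and Morel. It also gives the corresponding comparison for Arapura's motivic sheaves.

## 1. Introduction

Terenzi's factorization method [T1] was developed to complete the six operations on perverse Nori motives [IM, T2]. That construction takes place entirely within triangulated fibered categories. It raises two questions. Does a formalism known only at this level receive a realization from motives? And do the resulting motivic sheaves agree with those defined by Nori's original method, from pairs of varieties? We answer both.

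### Universality

Fix a separated noetherian scheme $B$ of finite dimension. We work with separated $B$-schemes of finite type. If $B$ is affine, one may use only the quasi-projective ones.

**Definition.** A *formalism* $\mathbb H$ is a pseudofunctor $S\mapsto\mathbb H(S)$, $f\mapsto f^*$, with values in idempotent complete symmetric monoidal triangulated categories, such that:

- **(F1)** For smooth $p$, the functor $p^*$ has a left adjoint $p_\sharp$ satisfying base change and the projection formula.
- **(F2)** $\mathbb H(\emptyset)=0$. For a closed immersion $i$ with open complement $j$, the functor $i^*$ has a fully faithful right adjoint and $(i^*,j^*)$ is conservative.
- **(F3)** Pullback along $\mathbb A^1_S\to S$ is fully faithful.
- **(F4)** For $p:\mathbb G_{m,S}\to S$, the cokernel $\mathbf G$ of the unit section $1\to p_\sharp1$ is $\otimes$-invertible.

A *morphism* is a pseudonatural transformation by symmetric monoidal triangulated functors that commutes with the $p_\sharp$. A *2-morphism* is a monoidal natural transformation compatible with the $f^*$. All structural transformations and 2-morphisms are required to respect shifts.

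These axioms hold for Ayoub's symmetric monoidal stable homotopy 2-functors [Ay1] and for the motivic triangulated categories of [CD], after idempotent completion. Axioms (F1) and (F2) are the monoidal version of Terenzi's *localic* condition.

Write $\mathrm{SH}_c$ for the formalism of constructible motivic spectra, and $\mathrm{DA}_c$ for that of constructible étale motives with rational coefficients.

**Theorem A.** *For every formalism $\mathbb H$ there is a morphism $\mathrm{SH}_c\to\mathbb H$. Between any two such morphisms there is exactly one 2-morphism, and it is invertible. If $\mathbb H$ is $\mathbb Q$-linear and the symmetry of $\mathbf G\otimes\mathbf G$ is $-1$, the same holds with $\mathrm{DA}_c$ in place of $\mathrm{SH}_c$.*

The best previous result is due to Drew and Gallauer [DG], building on Robalo [R]. They show that $\mathrm{SH}$ is initial among cocomplete formalisms valued in stable ∞-categories, and they describe the enhancement as necessary. To obtain the Nori and Hodge realizations compatibly with the operations, Tubach [Tu] first constructed enhancements using t-structures. Jacobsen and Terenzi [JT] gave another construction in the Nori case. Theorem A removes this step for all formalisms. For example, it applies directly to the triangulated formalism of [IM, T2].

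### Nori motives from pairs

Let $k\subset\mathbb C$, and let $S$ be a connected quasi-projective $k$-variety, possibly singular. Consider quasi-projective morphisms $f:X\to S$ and closed subsets $Y\subset X$, with open complement $j$. There are two relative versions of Nori's diagram.

- **(I)** Ivorra [I1] uses all triples $(X,Y,n)$, represented by the perverse sheaves ${}^pH^{-n}(f_!j_*j^*f^!\mathbb Q_S)$.
- **(II)** Arapura [Ar] uses the constructible sheaves $R^nf_*j_!\mathbb Q$, for those pairs for which all these sheaves commute with every base change.

The edges are the morphisms of pairs and the boundary maps of triples. In either case, let $\mathcal B$ be the target category of sheaves. Take the universal $\mathbb Q$-linear abelian category through which the representation factors, with a faithful exact functor to $\mathcal B$. Invert the endofunctor $\mathbb L$ induced by product with $(\mathbb G_m,\{1\},1)$, and call the result $\mathcal N(S)$.

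Let $h={}^pH^0$ in case (I) and $h=H^0$ in case (II). Let $\mathcal M(S)$ be the universal abelian factorization of
$$h\circ\mathrm{Bti}:\mathrm{DA}_c(S)\to\mathcal B .$$
In case (I) this is the category of perverse motives of Ivorra and Morel [IM].

**Theorem B.** *In both cases the canonical functor $\mathcal N(S)\to\mathcal M(S)$ is an equivalence.*

This was known for $S=\operatorname{Spec}k$, by way of Nori's realization functor; see [CG, IM]. Ivorra constructed a realization over smooth bases [I2]. The existence of six operations for Ivorra's categories is recorded as open in [RT]. With rational coefficients it now follows from Theorem B and [IM, T2]. We make no claim about the integral or effective versions, or about Arapura's earlier definition using controlled pairs.

### The geometric input

Let $\mathcal A=\mathcal A_S$ be the category of schemes affine and of finite type over $S$. Let $\mathcal P$ be the ∞-category of presheaves of spaces on $\mathcal A$. A presheaf is *finite* if it is built from representables by finite colimits. The *basic relations* are the following maps of finite presheaves:

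1. the projections $X\times\mathbb A^1\to X$;
2. the map from the initial presheaf to the empty scheme;
3. the maps $X_1\sqcup_{X_1\cap X_2}X_2\to X$, for closed subschemes $X_1,X_2$ covering the space $X$.

Let $\Sigma$ be a set of maps of finite presheaves that contains the basic relations. Let $\mathcal U_\Sigma$ be the full subcategory of the $\Sigma$-localization of $\mathcal P$ generated by $\mathcal A$ under finite colimits. Let $W_\Sigma$ be the class of morphisms of $\mathcal A$ that become invertible there. We omit $\Sigma$ when it consists of the basic relations only.

A *pair* $(X,Y)$ is an object of $\mathcal A$ with a closed subset. An *Eilenberg–Steenrod theory* is a family of contravariant functors $H^n$, $n\in\mathbb Z$, from pairs to abelian groups. It must have natural long exact sequences of pairs, be $\mathbb A^1$-invariant, and satisfy excision
$$H^n(X,X_2)\cong H^n(X_1,X_1\cap X_2)$$
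for covers as in 3. No chain-level structure is assumed.

**Theorem C.**

1. *The functor $\mathcal A[W_\Sigma^{-1}]\to\operatorname{Ho}\mathcal U_\Sigma$ is an equivalence of ordinary categories.*
2. *For every Eilenberg–Steenrod theory, the functors $X\mapsto H^n(X,\emptyset)$ invert $W$.*

Thus these functors, and all natural operations between them, extend uniquely from affine schemes to $\operatorname{Ho}\mathcal U$.

Treating surjections of rings as fibrations for polynomial homotopy is an idea from Cortiñas–Thom [CT] and Garkusha [G]. Here finite generation prevents pushouts along general morphisms. We use instead an algebraic form of Segal's constructions [Se]. Section 6 adapts the deformation argument of Morel and Voevodsky [MV].

## 2. Affine models

In §§2–5 products are taken over $S$. Every $X\in\mathcal A$ is a closed subscheme of some $\mathbb V=\operatorname{Spec}_S\operatorname{Sym}\mathcal E$ with $\mathcal E$ coherent. Scaling contracts $\mathbb V$ to its zero section.

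We present $\mathcal P$ by simplicial sets over the nerve $N\mathcal A$, with the contravariant model structure [L, §§2.1–2.2]. A diagram presents its colimit.

**Lemma 2.1.** *Let $F$ be a finite presheaf.*

(a) *$F$ is the colimit of a diagram in $\mathcal A$ indexed by a finite poset.*

(b) *The $\Sigma$-localization of $F$ is a filtered colimit of finite presheaves $F'$ equipped with $\Sigma$-equivalences $F\to F'$.*

*Proof.* (a) By attaching horns, a finite simplicial set over $N\mathcal A$ has a fibrant replacement that is a filtered union of finite simplicial sets weakly equivalent to it. So a map between presheaves presented by finite simplicial sets is presented by a map of finite simplicial sets, after enlarging the target. Double mapping cylinders then show that such presheaves are closed under pushouts. Finally, every finite simplicial set receives a cofinal map from a finite poset [L, §4.2.3].

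(b) The ∞-category of such maps $F\to F'$ has finite colimits, so it is filtered. Let $F_\infty$ be the colimit of the $F'$. Suppose $G\to G'$ is a $\Sigma$-equivalence of finite presheaves. Any map $G\to F_\infty$ factors through some $F'$, and so extends to $G'$ by way of $F'\sqcup_GG'$. Applying this to the members of $\Sigma$ and their iterated codiagonals shows that $F_\infty$ is local. ∎

A *framed diagram* is a poset $I$, a functor $X:I\to\mathcal A$, and a choice of closed immersions $X_i\subset\mathbb V_i$. Suppose $I$ is finite. For a nonempty chain $\sigma\subset I$, define the closed subscheme
$$\widetilde X_\sigma\subset\prod_{i\in I}\mathbb V_i$$
by requiring that $v_{\min\sigma}\in X_{\min\sigma}$ and that $v_i$ be the image of $v_{\min\sigma}$ for every $i\in\sigma$. Then
$$\widetilde X_\sigma\cong X_{\min\sigma}\times\prod_{i\notin\sigma}\mathbb V_i,
\qquad \widetilde X_\sigma\subset\widetilde X_\tau\quad\text{for }\tau\subset\sigma.$$
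Let $\Delta^I=\{t\in\mathbb A^I:\sum t_i=1\}$, with faces $\Delta^\sigma$. Put
$$Z(I)=\bigcup_\sigma\widetilde X_\sigma\times\Delta^\sigma\ \subset\ \prod_i\mathbb V_i\times\Delta^I .$$
This is an object of $\mathcal A$.

Let $\mathcal V$ be the localization of $\mathcal P$ at relations 1 and 2. The localization of a scheme $Y$ is $\operatorname{Hom}(-\times\Delta^\bullet,Y)$. Hence morphisms between schemes in $\operatorname{Ho}\mathcal V$ are actual morphisms modulo chains of $\mathbb A^1$-homotopies.

**Lemma 2.2.** *There is a morphism $\operatorname{colim}_IX\to Z(I)$ in $\mathcal V$ which is a $\Sigma$-equivalence.*

*Proof.* Let $F\subset Z(I)$ be the sieve generated by the closed subschemes $\widetilde X_\sigma\times\Delta^\sigma$. The inclusion of the sieve of a finite closed cover is a $\Sigma$-equivalence, by relation 3 and induction on the size of the cover. It remains to identify $F$ with $\operatorname{colim}_IX$ in $\mathcal V$.

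Let $J$ be the poset of pairs of nonempty chains $\tau\subset\sigma$, where $(\tau,\sigma)\le(\tau',\sigma')$ means $\tau\subset\tau'\subset\sigma'\subset\sigma$. Consider
$$F\longleftarrow\operatorname{colim}_J\ \widetilde X_\sigma\times\Delta^\tau\longrightarrow\operatorname{colim}_JX_{\min\sigma}\longrightarrow\operatorname{colim}_IX .$$

Let $(v,t)$ be a point of $F$ with values in a nonempty scheme, and put $\tau_0=\{i:t_i\ne0\}$. The fiber of the first map at this point is the poset of $(\tau,\sigma)$ with $\tau_0\subset\tau$ and $v\in\widetilde X_\sigma$. It is contracted by
$$(\tau,\sigma)\ge(\tau_0,\sigma)\le(\tau_0,\tau_0).$$
So the first map is invertible in $\mathcal V$.

The second map is a colimit of $\mathbb A^1$-homotopy equivalences. The third is an equivalence by cofinality: the preimage in $J$ of $I_{\ge i}$ is a subdivision of $I_{\ge i}$, and so is contractible. ∎

*Proof of Theorem C(1).* Lemmas 2.1 and 2.2 give the following for $X,Y\in\mathcal A$.

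(i) Every morphism $X\to Y$ in $\operatorname{Ho}\mathcal U_\Sigma$ is $s^{-1}g$, with $g:X\to Y'$ in $\mathcal A$ and $s:Y\to Y'$ in $W_\Sigma$.

(ii) If $g,g':X\to Y$ agree in $\operatorname{Ho}\mathcal U_\Sigma$, there is $s\in W_\Sigma$ such that $sg$ and $sg'$ are joined by a chain of $\mathbb A^1$-homotopies.

Indeed, the morphism or homotopy occurs in some finite $F'$ as in Lemma 2.1(b). In $\mathcal V$, this $F'$ maps to a scheme by a $\Sigma$-equivalence.

Homotopic maps agree in $\mathcal A[W_\Sigma^{-1}]$. Hence (i) and (ii) let us rewrite any $gt^{-1}$ as $s^{-1}g'$ in that category. So all its morphisms are left fractions, and two parallel ones have a common denominator. Now (i) gives fullness and (ii) gives faithfulness.

By (i), a span of schemes in $\mathcal U_\Sigma$ is isomorphic to a span in $\mathcal A$. By Lemma 2.2 its pushout is isomorphic to a scheme. This gives essential surjectivity. ∎

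**Remark 2.3.** A morphism $Y\to X$ in $\mathcal A$ factors as a closed immersion $Y\to X\times\mathbb V$ followed by a map in $W$. Pushouts of two closed immersions exist in $\mathcal A$, by the Artin–Tate lemma. Therefore every pushout in $\mathcal U$ is, up to isomorphism, a closed cover $X=X_1\cup X_2$.

## 3. Proof of Theorem C(2)

Apply the faithful exact functor $\operatorname{Hom}(-,\mathbb Q/\mathbb Z)$ to obtain a homology theory $H_*$. We will extend $H_*$ to all presheaves.

**Step 1: posets.** An inclusion $I'\subset I$ of a full subposet gives $Z(I')\to Z(I)$, by setting the new coordinates to zero. For any framed diagram put
$$H_*(I)=\operatorname{colim}_{I'\subset I\text{ finite}}H_*(Z(I')).$$

Filter $Z(I')$ by the length of the chains. Algebraic horns are $\mathbb A^1$-contractible, so the axioms give
$$H_{p+q}(T\times\Delta^p,T\times\partial\Delta^p)\cong H_q(T).$$
Excision and the usual computation of the cellular boundary give a convergent spectral sequence
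$$E^1_{p,q}=\bigoplus_{i_0<\dots<i_p}H_q(X_{i_0})\ \Longrightarrow\ H_{p+q}(I),$$
in which $d^1$ is the alternating sum of the face maps. Thus $E^1_{\bullet,q}=C_\bullet(I)\otimes_{\mathcal A}H_q$, where
$$C_p(I)=\bigoplus_{i_0<\dots<i_p}\mathbb Z[\operatorname{Hom}(-,X_{i_0})].$$

This bounded below complex of projective presheaves computes the sectionwise homology of $\operatorname{colim}_IX$. Call a map of diagrams a *weak equivalence* if it induces an equivalence of colimits in $\mathcal P$. If a full inclusion is a weak equivalence, it induces a chain homotopy equivalence on $C_\bullet$, and hence an isomorphism on $H_*$.

**Step 2: arbitrary maps of posets.** Let $\alpha:I\to J$ be a map of posets over $\mathcal A$, with unrelated framings. Its cylinder is $I\sqcup J$, with $i\le j$ whenever $\alpha(i)\le j$. The inclusion of $J$ is cofinal, so we may define
$$\alpha_*:H_*(I)\to H_*(\operatorname{Cyl}\alpha)\xleftarrow{\ \sim\ }H_*(J).$$

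The iterated cylinder of two composable maps $\alpha,\beta$ contains the cylinders of $\alpha$, $\beta$ and $\beta\alpha$. Hence $(\beta\alpha)_*=\beta_*\alpha_*$. The map $\mathrm{id}_*$ is idempotent, and invertible by Step 1, so it is the identity. For a full inclusion $\alpha$, the inclusion $\operatorname{Cyl}\alpha\subset\operatorname{Cyl}\mathrm{id}_J$ shows that we recover the map of Step 1.

So $H_*$ is a functor on posets over $\mathcal A$. It is independent of framings and inverts weak equivalences.

**Step 3: presheaves.** For a simplicial set $K$, let $P(K)$ be the poset of pairs $(a,x)$, where $a\subset\mathbb N$ is finite and nonempty and $x:N(a)\to K$ is a simplex. The order is restriction. We claim that the last vertex map $NP(K)\to K$ is a weak equivalence for every $K$ over $N\mathcal A$.

Both sides preserve colimits and monomorphisms, so skeletal induction reduces us to $K=N[m]$. Then $P(K)$ is the poset of finite nonempty chains in $Q=[m]\times\mathbb N$, where $(i,n)<(i',n')$ means $i\le i'$ and $n<n'$. The chains with last vertex in $Q_i=\{i,\dots,m\}\times\mathbb N$ deformation retract onto the chains contained in $Q_i$. Since $Q_i$ is directed, the last vertex map is cofinal. This proves the claim.

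Thus $K\mapsto H_*(P(K))$ defines a functor $\widehat H_*$ on $\operatorname{Ho}\mathcal P$, with $\widehat H_*(\operatorname{colim}_IX)=H_*(I)$.

It extends $H_*$ on $\mathcal A$. On objects, $Z(\{0\})=X_0$. For a morphism $g:X_0\to X_1$, the two resulting maps $X_0\to Z(\{0<1\})$ are joined by the linear homotopies
$$(x,0;1,0)\sim(x,gx;1,0)\sim(x,gx;0,1)\sim(0,gx;0,1).$$

**Step 4: colimits.** Suppose $K=K_1\cup K_2$. For finite $I\subset P(K)$ put $I_r=I\cap P(K_r)$. Every chain in $I$ lies in $I_1$ or in $I_2$. So $Z(I)$ is covered by the closed subschemes $Z(I_r)\times\prod_{i\notin I_r}\mathbb V_i$, whose intersection is the analogous subscheme for $I_1\cap I_2$.

Hence $\widehat H_*$ has Mayer–Vietoris sequences for pushouts. It also takes coproducts to direct sums. The class of maps it inverts is therefore closed under coproducts, cobase change and two-out-of-three, so it is strongly saturated. By [L, Proposition 5.5.4.15], it remains to show that this class contains the basic relations.

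**Step 5: the relations.** Relations 1 and 2 are immediate. For a closed cover $T=T_1\cup T_2$, let $I$ be the span $T_1\leftarrow T_1\cap T_2\to T_2$. Let $I^+$ be obtained by adding the final object $T$. Frame both diagrams using a single embedding $T\subset\mathbb V$. Put
$$Z'(I)=\bigcup_\sigma T_{\min\sigma}\times\Delta^\sigma\subset T\times\Delta^I,$$
and define $Z'(I^+)$ likewise. The diagonal maps $Z'\to Z$ are isomorphisms on $E^1$, hence on $H_*$.

The scheme $Z'(I^+)$ contracts linearly to $T$. The scheme $Z'(I)$ is a union of two mapping cylinders, which contract to $T_1$ and $T_2$ and meet in $T_1\cap T_2$. By Mayer–Vietoris, $Z'(I)\to T$ is an isomorphism on $H_*$. Therefore $H_*(I)\cong H_*(I^+)$, which is relation 3. ∎

## 4. Universal classes

Let $\mathbb H$ be a formalism and $(X,Y)$ a pair. Write $f:X\to S$, $i:Y\to X$ and $j:X\setminus Y\to X$. Put $L=j_\sharp j^*$ and $Q=i_*i^*$. Axioms (F1) and (F2) give functorial distinguished triangles
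$$LF\xrightarrow{\epsilon}F\xrightarrow{\eta}QF\xrightarrow{\delta}LF[1],$$
with $\operatorname{Hom}(\ker i^*,\ker j^*)=0$; see [T1, §3] or [Ay1, §1.4.4].

For $A\in\mathbb H(S)$ put
$$H(X,Y;A)=\operatorname{Hom}_{\mathbb H(X)}(1,Lf^*A),\qquad H(X;A)=H(X,\emptyset;A).$$
Then $H(Y;A)=\operatorname{Hom}(1,Qf^*A)$, and $\delta$ induces $\partial:H(Y;A)\to H(X,Y;A[1])$.

The groups $H(X,Y;A[n])$ form an Eilenberg–Steenrod theory. Indeed, pullback along a map of pairs preserves $\ker i^*$. It therefore induces a unique morphism of localization triangles [BBD, Proposition 1.1.9], which gives functoriality and the naturality of $\partial$. Excision holds because, for the pair $(X,X_2)$, the object $Lf^*A$ is supported on $X_1$. Homotopy invariance is (F3).

By Theorem C, $H(-;A)$ is a functor on $\operatorname{Ho}\mathcal U$.

Call a class $u\in H(X,Y;M)$ *universal* if $\varphi\mapsto\varphi u$ is a bijection $\operatorname{Hom}(M,A)\to H(X,Y;A)$ for every $A$.

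A *class triangle* on $(X,Y)$ is a distinguished triangle $N\xrightarrow aM\xrightarrow bC\xrightarrow cN[1]$ in $\mathbb H(S)$ together with classes
$$y\in H(Y;N),\qquad x\in H(X;M),\qquad z\in H(X,Y;C)$$
such that
$$x|_Y=ay,\qquad z|_X=bx,\qquad \partial y=-cz. \tag{4.1}$$
A class triangle gives a map of long exact sequences. So if two of its classes are universal, the third is universal too.

The next lemma makes functorial cones unnecessary.

**Lemma 4.1.** *Fix a distinguished triangle as above. Any $x,y$ with $x|_Y=ay$ extend to a class triangle. So do any $y,z$ with $\partial y=-cz$.*

*Proof.* Pull the triangle back to $X$. Choose a distinguished triangle
$$N\xrightarrow nV\xrightarrow{z_0}LC\xrightarrow{c\epsilon}N[1]$$
and a morphism $(\mathrm{id},x_0,\epsilon)$ from it to the given one. Both $Qn$ and $Lx_0$ are invertible. Put $y_0=(Qn)^{-1}\eta_V:V\to QN$. Then
$$y_0n=\eta_N,\qquad \eta x_0=(Qa)y_0,\qquad \epsilon z_0=bx_0.$$

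Extend $(\mathrm{id},y_0)$ to a morphism $(\mathrm{id},y_0,\gamma)$ into the distinguished triangle
$$N\xrightarrow\eta QN\xrightarrow\delta LN[1]\xrightarrow{-\epsilon[1]}N[1].$$
We have $-\epsilon[1]\gamma=c\epsilon$ and $\operatorname{Hom}(LC,QN)=0$, so $\gamma=-Lc$. Thus every $v:1\to V$ gives classes $(y_0v,x_0v,z_0v)$ satisfying (4.1).

For a morphism of distinguished triangles whose first component is invertible, the square on the other two components is a weak pullback. This follows by a diagram chase in the long exact sequences. Applying it to $(\mathrm{id},y_0,\gamma)$ shows that every compatible pair $(y,z)$ comes from some $v$. Applying it to $(Lx_0,x_0,Qx_0)$ shows the same for $(x,y)$. ∎

There are three operations on classes:

- base change along $T\to S$;
- applying a morphism of formalisms;
- external product with a fixed class in $H(X';M')$.

Each is induced by a triangulated functor preserving $\ker i^*$ and $\ker j^*$, and hence the localization triangles. So each commutes with restriction along maps of pairs and preserves class triangles.

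Base change and product with a scheme preserve the basic relations, and so preserve $W$. By Theorem C the three operations extend to $\operatorname{Ho}\mathcal U$.

Let $\mathcal U^{\rm sm}\subset\mathcal U$ be generated under finite colimits by the smooth schemes in $\mathcal A$. It is stable under products and base change. Call a scheme *cellular* if it lies in $\mathcal U^{\rm sm}$. Such a scheme may be singular.

**Proposition 4.2.** *Every cellular $X$ has a universal class $u_X\in H(X;M(X))$. These classes remain universal after base change and after applying a morphism of formalisms. The external product of two of them is universal.*

*Proof.* For smooth $X$, take $M(X)=f_\sharp1$ and the unit of the adjunction. The assertions follow from (F1) and the definition of a morphism.

By Theorem C(2), each assertion is invariant under $W$. By Remark 2.3, it suffices to pass from $X_1$, $X_2$ and $Y=X_1\cap X_2$ to $X=X_1\cup X_2$.

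Let $a:M(Y)\to M(X_1)$ classify $u_{X_1}|_Y$, and choose a cone $C$. Lemma 4.1 gives a universal class
$$z\in H(X_1,Y;C)=H(X,X_2;C).$$
Let $c':C\to M(X_2)[1]$ be determined by $\partial u_{X_2}=-c'z$. Complete $c'$ to a distinguished triangle. The second part of Lemma 4.1 gives a universal class on $X$.

Applying base change or a morphism of formalisms to these two class triangles proves the second assertion inductively. For products, apply the same induction to each factor in turn. ∎

We obtain symmetric monoidal functors
$$M:\operatorname{Ho}\mathcal U^{\rm sm}(S)\to\mathbb H(S),$$
pseudonatural in $S$. Every coherence diagram commutes, since this can be tested on universal classes.

Likewise, every pair of cellular schemes has a corepresenting object $M(X,Y)$ and a distinguished triangle
$$M(Y)\to M(X)\to M(X,Y)\xrightarrow{c_{X,Y}}M(Y)[1]. \tag{4.2}$$
Its maps are determined by (4.1), so it is functorial in the pair.

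## 5. Proof of Theorem A

**Step 1: pointed objects.** For pointed $K\in\mathcal U^{\rm sm}_*$, let $\widetilde M(K)$ be the cokernel of the split monomorphism $1=M(S)\to M(K)$. Write $X/Y$ for the cofiber in $\mathcal U$. We claim that there is an isomorphism under $M(X)$,
$$\widetilde M(X/Y)\cong M(X,Y), \tag{5.1}$$
natural in cellular pairs.

Call a pair *special* if $Y\to S$ is in $W$. For special pairs, both sides are canonically the cokernel of $M(Y)\to M(X)$. In general, choose $Y\subset\mathbb V$. Both functors invert
$$(X,Y)\to(X\cup_Y\mathbb V,\mathbb V),$$
and the target is special. This defines (5.1).

Given a map of pairs and choices $\mathbb V,\mathbb V'$ for its source and target, use the embedding $Y\subset\mathbb V\times\mathbb V'$. The resulting special pair maps to both chosen special pairs. This proves independence of choices and naturality.

**Step 2: smash products.** By (4.2), (5.1) and Remark 2.3, $\widetilde M$ of a cofiber is a cone of the corresponding map under $M$. In particular
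$$M(K\vee K')=1\oplus\widetilde MK\oplus\widetilde MK'.$$
The cofiber sequence $K\vee K'\to K\times K'\to K\wedge K'$ then identifies $\widetilde M(K\wedge K')$ with the split quotient $\widetilde MK\otimes\widetilde MK'$ of $M(K\times K')$. So $\widetilde M$ is symmetric monoidal and pseudonatural in $S$, with coherence inherited from $M$.

**Step 3: boundary maps.** Identify $S^1$ with $\mathbb A^1/\{0,1\}$. The boundary map of this pair, followed by projection to $M(\{0\})[1]$, is an isomorphism
$$\sigma:\widetilde M(S^1)\xrightarrow{\sim}1[1].$$
It is compatible with base change, and it gives natural isomorphisms $\widetilde M(K\wedge S^1)\cong\widetilde M(K)[1]$. We show that $\widetilde M$ then takes Puppe sequences to distinguished triangles.

Let $Y$ be cellular and $P$ a cellular pair. Products preserve class triangles. So the product of universal classes gives an isomorphism $M(Y\times P)\cong M(Y)\otimes M(P)$ that carries $c_{Y\times P}$ to $\mathrm{id}\otimes c_P$. This isomorphism agrees with the one from Step 2. Indeed, by naturality it suffices to compare them for special $P=(X',Y')$, where both are induced on split quotients by $M(Y\times X')\cong M(Y)\otimes M(X')$.

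Put $C=X\times\{1\}\cup Y\times\mathbb A^1$. With $S^1$ suitably oriented, the Puppe boundary $b:X/Y\to Y_+\wedge S^1$ is the zigzag
$$(X,Y)\xleftarrow{\sim}(C,Y\times0)\to(C,\,Y\times0\sqcup X\times1)\xleftarrow{\sim}Y\times(\mathbb A^1,\{0,1\}).$$
Naturality of (4.2) along this zigzag gives
$$c_{X,Y}=(\mathrm{id}\otimes\sigma)\circ\widetilde M(b).$$
So the Puppe sequence of $Y_+\to X_+$ goes to (4.2).

For a pointed map $K\to K'$, the image of its Puppe sequence is a direct summand of the image for $K_+\to K'_+$, with complement $1=1\to0$. It is therefore distinguished.

**Step 4: passage to $\mathrm{SH}_c$.** Let $\mathcal F(S)$ be the ∞-category of finite pointed presheaves on the smooth schemes in $\mathcal A_S$. One obtains $\mathrm{SH}_c(S)$ from $\operatorname{Ho}\mathcal F(S)$ in four steps: invert $S^1$, take a Verdier quotient, invert $\mathbf G$, and split idempotents [R]. The quotient is by the cones of the following maps [AHW, §§2.3, 3.2, 3.3]:

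- the projections $X\times\mathbb A^1\to X$;
- the sieves of finite covers of $X$ by affine opens;
- the maps $U\sqcup_{U\times_XV}V\to X$, for Nisnevich squares of affine schemes.

Each of the four steps has a universal property for symmetric monoidal functors into ordinary idempotent complete categories. Monoidal isomorphisms between such functors extend uniquely through each step.

Compose $\widetilde M$ with the functor $\mathcal F(S)\to\mathcal U^{\rm sm}_*$. By Step 3 the result extends to a triangulated functor after inverting $S^1$. It inverts the first kind of map.

A map $\phi:F\to X$ of the other two kinds can be regarded as a map of presheaves over $X$. As such, it becomes an equivalence on each member of a finite stratification of $X$. By base change and (F2), $M(\phi)$ is invertible in $\mathbb H(X)$.

For $p:X\to S$, the group $H(F;A)$ computed over $S$ equals $H(F;p^*A)$ computed over $X$. This is clear for schemes, and follows in general from Theorem C(1). So $M(\phi)$ is also invertible in $\mathbb H(S)$.

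Using (F4), we get symmetric monoidal functors $R:\mathrm{SH}_c(S)\to\mathbb H(S)$, pseudonatural in $S$. Before idempotent completion, every distinguished triangle is a twist of a Puppe triangle. Hence the functors are triangulated, by Step 3 and [BS].

**Step 5: smooth direct images.** Let $f:X\to S$ be smooth and affine. In any formalism, the unit $1\to f^*f_\sharp1$ is obtained by applying $M$ over $X$ to the diagonal $X\to X\times X$. So $R$ preserves this unit, and the exchange map $f_\sharp1\to R(f_\sharp1)$ is invertible.

Now let $p:T\to S$ be smooth. By composition of exchange maps, $p_\sharp R\to Rp_\sharp$ is invertible on the motives of affine schemes smooth over $T$. By the projection formula it is invertible on their twists. These objects generate $\mathrm{SH}_c(T)$, so $R$ is a morphism.

**Step 6: uniqueness.** For $E\in\mathrm{SH}_c(S)$, consider the presheaf of spaces
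$$\Gamma_E(X)=\operatorname{Map}_{\mathrm{SH}(X)}(1,f^*E).$$
It is local for the basic relations. By Theorem C(1), $H(K;E)=\pi_0\operatorname{Map}(K,\Gamma_E)$ for all $K\in\mathcal U$, compatibly with products and base change. The restriction of $\Gamma_E$ to smooth schemes is $\Omega^\infty E$.

So, for a finite presheaf $F$ on the smooth schemes in $\mathcal A$, the unit $F\to\Omega^\infty\Sigma^\infty_+F$ gives a universal class $u_F\in H(F;\Sigma^\infty_+F)$. These classes are natural, multiplicative and compatible with base change.

Let $\Psi,\Psi':\mathrm{SH}_c\to\mathbb H$ be morphisms. By Proposition 4.2, both $\Psi(u_F)$ and $\Psi'(u_F)$ are universal. There is thus a unique isomorphism
$$\alpha_F:\Psi(\Sigma^\infty_+F)\to\Psi'(\Sigma^\infty_+F)$$
carrying the first class to the second. It is natural, monoidal and compatible with base change. It passes to pointed objects by taking cokernels, and then to $\mathrm{SH}_c$ as in Step 4.

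Any monoidal transformation $\Psi\to\Psi'$ compatible with base change carries $\Psi(u)$ to $\Psi'(u)$, for every class $u$. This proves that $\alpha$ is unique.

It also proves that $\alpha$ respects shifts. Indeed, the boundary map in the class triangle of $(\mathbb A^1,\{0,1\})$ is determined by its classes, so $\alpha$ commutes with $\sigma$. This is compatibility with the shift at the unit object, and monoidality gives it everywhere.

**Step 7: rational motives.** One obtains $\mathrm{DA}_c$ from $\mathrm{SH}_c$ by rationalizing, splitting idempotents, and taking the factor on which the symmetry of $\mathbf G\otimes\mathbf G$ is $-1$ [CD, Theorems 16.2.13 and 16.2.18]. Under the stated hypotheses, morphisms and 2-morphisms factor uniquely through this process. ∎

## 6. Two embeddings into cdh-motivic spectra

From now on $k\subset\mathbb C$ and all bases are quasi-projective over $k$. Let $\underline{\mathrm{SH}}(S)$ be the stable motivic category built from all $S$-schemes of finite type with the cdh topology. Let $\mathcal C(S)$ be the homotopy category of its compact objects. We use the following facts.

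- Every $g^*$ on $\underline{\mathrm{SH}}$ has a left adjoint $g_\sharp$, with base change and the projection formula.
- The monoidal functor $\iota:\mathrm{SH}(S)\to\underline{\mathrm{SH}}(S)$ is fully faithful (Cisinski; see Khan [K]). It commutes with pullbacks and with smooth $p_\sharp$. Let $\rho$ be its right adjoint.
- By resolution of singularities, $\mathcal C(S)$ is generated as a thick subcategory by twists of quasi-projective $S$-schemes that are smooth over $k$.
- $\mathrm{SH}_c$ is stable under the six operations. The object $\omega_S=a^!1$, for $a:S\to\operatorname{Spec}k$, is dualizing. The objects $q_*1(n)$ with $q$ projective generate $\mathrm{SH}_c(S)$ [Ay1, Chapter 2].

For $K\in\mathcal C(S)$ and $A\in\mathrm{SH}_c(S)$, put
$$C^*(K;A)=\rho\,\underline{\operatorname{Hom}}(K,\iota A),\qquad C^*K=C^*(K;1),\qquad C_*K=\underline{\operatorname{Hom}}(C^*(K;\omega_S),\omega_S).$$
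Adjunction gives $C^*(\iota E;A)=\underline{\operatorname{Hom}}(E,A)$ and $C^*(g_\sharp K;A)=g_*C^*(K;g^*A)$. Consequently
$$C^*(X/Y)=f_*j_!1,\qquad C_*(X/Y)=f_!j_*j^*f^!1,\qquad C_*\iota\cong\mathrm{id}.$$

**Lemma 6.1.** *If $S$ is smooth over $k$, then $C^*:\operatorname{Hom}(1,K)\to\operatorname{Hom}(C^*K,1)$ is bijective for every $K\in\mathcal C(S)$.*

*Proof.* Let $\Delta\subset S^2=S\times_kS$ be the diagonal, with normal bundle $T$. Let $D$ be the blow-up of $\Delta\times0$ in $S^2\times\mathbb A^1$. It contains $\Delta\times\mathbb A^1$ and $D_0=\operatorname{Bl}_\Delta S^2$. The fiber at $1$ and the exceptional divisor give maps in $\mathcal C(S^2)$:
$$S^2/(S^2-\Delta)\longrightarrow D/(D-\Delta\times\mathbb A^1)\longleftarrow\mathbb P(T\oplus1)/\mathbb P(T). \tag{6.1}$$

The second map is invertible. Indeed, $D-\Delta\times\mathbb A^1$ is a line bundle over $D_0$, so the middle term is $D/D_0$. By cdh descent, the map $D_0/\mathbb P(T)\to D/\mathbb P(T\oplus1)$ is the isomorphism $S^2/\Delta\to(S^2\times\mathbb A^1)/(\Delta\times0)$. Hence $D/D_0\cong\mathbb P(T\oplus1)/\mathbb P(T)$.

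Apply $\mathrm{pr}_{2\sharp}(\mathrm{pr}_1^*K\otimes-)$ to (6.1). The last term becomes $K\otimes\operatorname{Th}(T)$. Tensoring with $\operatorname{Th}(T)^{-1}$ gives an exact functor $G$ and a natural transformation $\gamma_K:GK\to K$. They have three properties.

(a) *$GK$ lies in $\iota\,\mathrm{SH}_c(S)$.* It suffices to take $K=X$ smooth over $k$. The first term of (6.1) then becomes $(X\times_kS)/(X\times_kS-X)$, a quotient of smooth $S$-schemes.

(b) *$\gamma_1$ is invertible.* This is homotopy purity over $S$ [MV, §3, Theorem 2.23].

(c) *$C^*\gamma_K$ is invertible.* Again take $K=X$ smooth over $k$. The unit is pulled back from $k$. So it suffices to show that the first map becomes invertible after pulling back to any smooth $V\to S$ and regarding the result over $k$. It is then induced by the fiber at $1$,
$$(X\times_kV,\ X\times_SV)\longrightarrow(X\times_SD\times_SV,\ X\times_SV\times\mathbb A^1).$$
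This is a transversal map of smooth closed pairs over $k$. The induced map on quotients by the open complements is invertible, by purity and homotopy invariance.

Now consider
$$\operatorname{Hom}(1,GK)\to\operatorname{Hom}(1,K)\to\operatorname{Hom}(C^*K,1)\cong\operatorname{Hom}(C^*GK,1),$$
where the last isomorphism is (c). The first map is surjective by (b) and naturality. The composite is bijective by (a), because $1$ is dualizing on a smooth variety. Hence the second map is bijective. ∎

Let $\mathcal C^{\rm pr}(S)\subset\mathcal C(S)$ be the thick subcategory generated by twists of projective $S$-schemes.

**Proposition 6.2.** *Let $S$ be any quasi-projective variety.*

(a) *The functor $C^*:\mathcal C^{\rm pr}(S)^{\rm op}\to\mathrm{SH}_c(S)$ is an equivalence. Every $K\in\mathcal C(S)$ has a map to an object of $\mathcal C^{\rm pr}(S)$ that is inverted by $C^*$.*

(b) *For every quasi-projective pair $(X,Y)$ there is a map $\iota E\to X/Y$, with $E\in\mathrm{SH}_c(S)$, that is inverted by $C_*$.*

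*Proof.* (a) We show that
$$C^*:\operatorname{Hom}(K,K')\to\operatorname{Hom}(C^*K',C^*K) \tag{6.2}$$
is bijective whenever $K'\in\mathcal C^{\rm pr}(S)$. We may take $K=g_\sharp1$, where $g:V\to S$ and $V$ is smooth over $k$. By Lemma 6.1 and proper base change, (6.2) is then the composite of the bijections
$$\operatorname{Hom}(1,g^*K')\cong\operatorname{Hom}(C^*g^*K',1)\cong\operatorname{Hom}(g^*C^*K',1)=\operatorname{Hom}(C^*K',g_*1).$$

So $C^*$ is fully faithful on $\mathcal C^{\rm pr}(S)$. Its image is thick and contains the generators $q_*1(n)$, so it is an equivalence. For the last assertion, choose $K'\in\mathcal C^{\rm pr}(S)$ with $C^*K'\cong C^*K$ and apply (6.2).

(b) Factor $X\to S$ as a closed immersion $X\to V$ followed by a smooth map $p:V\to S$. Regard $K=X/Y$ as an object of $\mathcal C^{\rm pr}(V)$. Put $F=C^*K$ and $E=\underline{\operatorname{Hom}}(F,1)$. By (6.2), there is $\phi:\iota E\to K$ such that $C^*\phi$ is the canonical map $F\to\underline{\operatorname{Hom}}(E,1)$.

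The object $\omega=p^*\omega_S$ is dualizing on $V$. The natural map $C^*(-)\otimes\omega\to C^*(-;\omega)$ is invertible at $K$, by the projection formula. It identifies $C^*(\phi;\omega)$ with the evaluation map
$$F\otimes\omega\to\underline{\operatorname{Hom}}(E,\omega).$$
Since $E=\underline{\operatorname{Hom}}(F\otimes\omega,\omega)$, this is the biduality isomorphism. So $p_\sharp\phi$ is the required map. ∎

## 7. Proof of Theorem B

We first check that Theorem C(1) applies to finite cdh-motivic spaces. Zariski sheaves on $S$-schemes of finite type form the localization of $\mathcal P$ at the sieves of finite open covers in $\mathcal A$. In this localization every $S$-scheme of finite type is built from $\mathcal A$ by finite colimits. The argument of Lemma 2.1(b) then lifts the Nisnevich, blow-up and $\mathbb A^1$ relations to maps of finite presheaves. The basic relations are cdh-motivic equivalences. This gives a suitable set $\Sigma$.

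We treat the two cases together.

- In case (I), put $\mathcal C'=\mathcal C(S)$, $\Gamma=C_*$ and $s=\iota$.
- In case (II), let $\mathcal C'$ consist of those $K$ for which every base change map $g^*C^*K\to C^*g^*K$ has invertible Betti realization. This is a thick subcategory, stable under twists and containing $\mathcal C^{\rm pr}(S)$. Put $\Gamma=C^*$, and let $s$ be the inverse of the equivalence in Proposition 6.2(a). Here $\Gamma$ and $s$ are contravariant.

In both cases $\Gamma s\cong\mathrm{id}$. A quasi-projective pair $P=(X,Y)$ occurs in the diagram exactly when $X/Y\in\mathcal C'$. We replace schemes by their reductions where needed.

Put $\beta=h\circ\mathrm{Bti}\circ\Gamma$. Betti realization commutes with the six operations on constructible objects [Ay2]. So the representation defining $\mathcal N(S)$ is $(P,n)\mapsto\beta((X/Y)[-n])$. Write $N(P,n)$ for the corresponding object of $\mathcal N(S)$.

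For such $P$, call
$$K(P,n,r)=(X/Y)(-r)[-n],\qquad n,r\ge0,$$
a *symbol*.

**Lemma 7.1.** *The functor $\beta$ lifts to an additive functor $\widetilde\beta:\mathcal C'\to\mathcal N(S)$ with $\widetilde\beta K(P,n,r)=\mathbb L^{-r}N(P,n)$.*

*Proof.* Call a morphism between symbols *good* if its image under $\beta$ lifts to $\mathcal N(S)$. Lifts are unique, because $\mathcal N(S)\to\mathcal B$ is faithful. Since this functor is also exact, good morphisms are closed under inverses as well as composition.

Maps of pairs are good. So are the isomorphisms
$$K(P\wedge(\mathbb G_m,1),n+1,r+1)\cong K(P,n,r)\cong K(P\wedge(\mathbb A^1,\{0,1\}),n+1,r),$$
where $\wedge$ denotes the product of pairs. The first is good by the definition of $\mathbb L$. The second is composed of a boundary edge and an excision edge.

Morphisms between suspension spectra of finite spaces are computed by a colimit over suspensions. So, up to these good isomorphisms, any morphism of symbols comes from a map of pointed cdh-motivic spaces $\phi:X/Y\to X'/Y'$.

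Jouanolou's device lets us make $X$ and $X'$ affine. Gluing in a scheme $\mathbb V$, as in Step 1 of §5, lets us make $Y$ and $Y'$ contractible over $S$. These replacements are maps of pairs and motivic equivalences. In particular they preserve membership in $\mathcal C'$.

Now $X\simeq X/Y$ as unpointed spaces, and $X_+\cong(X/Y)\oplus1$ lies in $\mathcal C'$. The same holds for $X'$. By Theorem C(1), the unpointed map underlying $\phi$ is a fraction
$$X\to X''\xleftarrow{\sim}X'$$
of morphisms of schemes. Hence $X_+\to X'_+$ is good.

The object $N(X,Y,n)$ is a quotient of $N(X,\emptyset,n)$ in case (I), and a subobject of it in case (II). The lifted map passes to these quotients or subobjects because it does so in $\mathcal B$. Thus $\phi$ is good.

This defines $\widetilde\beta$ on symbols, and faithfulness makes it additive. The twists and shifts of finite pointed spaces form a dense triangulated subcategory of $\mathcal C(S)$. It therefore contains $K\oplus K[1]$ for every $K\in\mathcal C'$. By Theorem C(1), a finite pointed space is an affine scheme with a section, so $K\oplus K[1]$ is isomorphic to a symbol. Hence $\widetilde\beta$ extends to $\mathcal C'$ by splitting idempotents. ∎

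*Proof of Theorem B.* Let $\widetilde h:\mathrm{DA}_c(S)\to\mathcal M(S)$ be the universal functor. The representation given by $\widetilde h\Gamma$ induces the canonical faithful exact functor
$$\Psi:\mathcal N(S)\to\mathcal M(S),$$
under which $\mathbb L$ becomes a Tate twist. We have $\Psi\widetilde\beta\cong\widetilde h\Gamma$ over $\mathcal B$.

In the other direction, $\widetilde\beta s:\mathrm{SH}_c(S)\to\mathcal N(S)$ is an additive lift of $h\circ\mathrm{Bti}$. It extends to the rational idempotent completion. There it kills the factor complementary to $\mathrm{DA}_c(S)$, because Betti realization does. The universal property therefore gives a faithful exact functor
$$\Phi:\mathcal M(S)\to\mathcal N(S)$$
with $\Phi\widetilde h\cong\widetilde\beta s$ over $\mathcal B$. Since $\Psi\Phi\widetilde h\cong\widetilde h\Gamma s\cong\widetilde h$ over $\mathcal B$, we get $\Psi\Phi\cong\mathrm{id}$.

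For $N\in\mathcal N(S)$, the objects $N$ and $\Phi\Psi N$ have canonically isomorphic images in $\mathcal B$. It remains to lift this isomorphism to $\mathcal N(S)$.

Let $K$ be a symbol. Proposition 6.2 gives a map $s\Gamma K\to K$ in case (I), and a map $K\to s\Gamma K$ in case (II), inducing the canonical isomorphism under $\Gamma$. Applying $\widetilde\beta$ gives the required lift for $N=\widetilde\beta K$.

The objects for which the lift exists are closed under finite sums. By exactness and faithfulness, they are also closed under subobjects and quotients. By the universal property, every object of $\mathcal N(S)$ is a subquotient of a finite sum of objects $\mathbb L^{-r}N(P,n)$. So the lift always exists, and it is natural by faithfulness. Hence $\Phi\Psi\cong\mathrm{id}$. ∎
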